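\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{deftn}[theo]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\calF}{\mathcal F}

\title{Dense $p$-Adic Entire Curves Omitting a Calabi--Yau Hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a non-archimedean entire curve in $\PP^n$ which omits a smooth
hypersurface of degree $n+1$ need not be algebraically degenerate. For every
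$n \geq 2$ and every algebraically closed complete non-archimedean field, we
construct Zariski dense curves omitting each member of an explicit open set of
such hypersurfaces. This covers all smooth plane cubics with non-integral
$j$-invariant. For $n \geq 3$, we also obtain dense entire curves inside the
hypersurfaces themselves. The curves are limits of iterated slope factorizations.
\end{abstract}

\section{Introduction}

Deciding which algebraic varieties contain a Zariski dense entire curve is a
basic problem in value distribution theory. Over $\C$, varieties with trivial
canonical or logarithmic canonical class are expected to contain such curves, as
elliptic curves and $\C^\times$ do. Over a non-archimedean field such as $\C_p$,
there is no global exponential and both examples disappear. An entire function
without zeros is constant, and so is any analytic map from $\A^1$ to a curve of
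positive genus \cite{Ber} or to an abelian variety \cite{Ch94}. A conjecture
usually attributed to Cherry (see \cite{Ch93}) predicts that entire curves in K3
surfaces are likewise algebraically degenerate.

This article deals with the logarithmic form of the problem. The complement of a
smooth hypersurface $D \subset \PP^n$ has trivial logarithmic canonical class
exactly when $\deg D = n+1$. Must a non-archimedean entire curve omitting such a
hypersurface be algebraically degenerate? The answer is yes for $n = 1$. In the
plane, a dense curve can omit a line or a conic, and the first unknown case is
that of a smooth cubic.

Much is known when the omitted divisor has several components. An entire curve in
$\PP^n$ is constant if it omits $n+1$ hypersurfaces in general position
\cite{Ru}, or $n$ smooth transversal hypersurfaces of degree at least $2$
\cite{AWW}; see \cite{LinW,LW} for other ambient varieties. An, Cherry and Wang
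\cite{ACW} prove degeneracy as soon as the number of omitted components exceeds
the rank of the group they generate in the N\'eron--Severi group. On $\PP^n$,
this requires two components. None of these results applies to an irreducible
hypersurface, and we know of no earlier result, in either direction, for a smooth
one of degree $n+1 \geq 3$.

We work near the degeneration of $D$ to the union of the coordinate hyperplanes,
a classical tool for finding curves on Calabi--Yau hypersurfaces \cite{Katz}. We
first draw a tropical curve and then lift it. This principle is well established
for finite tropical curves, which give algebraic curves or compact analytic ones
\cite{NS,Yu}, and the underlying affine geometry is described in \cite{KS}. Our
tropical curves have infinitely many vertices, at distances from each other which
may tend to zero. We lift them by a direct argument, independent of these works.

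\medskip

\noindent
{\bf Main Results.}
Let $K$ be an algebraically closed field, complete for a nontrivial
non-archimedean absolute value. Let $n \geq 2$ and consider the hypersurface
$D \subset \PP^n$ defined by
\begin{equation} \label{eq:F}
F = X_0 X_1 \cdots X_n + t \, G(X_0, \ldots, X_n), \qquad 0 < |t| < 1,
\end{equation}
where $G$ is a form of degree $n+1$ with integral coefficients. Assume that the
reduction of $G$ does not vanish at the coordinate points and, if $n \geq 3$,
that it has only simple zeros on the coordinate lines. These conditions are open,
and they hold when the reduction of $G$ is general.

Our main result, Theorem~\ref{theo:main}, says that $\PP^n \setminus D$ then
contains a Zariski dense entire curve. The question above therefore has a
negative answer for all $n \geq 2$ and all $K$, in any characteristic. For
$n = 2$, the theorem applies to every smooth cubic with $|j| > 1$
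(Corollary~\ref{cor:cubic}), and Proposition~\ref{prop:constant} shows that the
condition on $j$ cannot simply be dropped. In characteristic zero, $n+1$ should
be the largest degree for which dense curves exist: beyond it the complement is
of logarithmic general type, and conjectures of Green--Griffiths--Lang type
predict degeneracy (compare \cite{JV}).

When $n \geq 3$ and $D$ is smooth, the same theorem provides a Zariski dense
entire curve in $D$. We thus get open sets of Calabi--Yau hypersurfaces with a
dense entire curve in each dimension at least $2$. They include quartic K3
surfaces and, in residue characteristic other than $5$, the Dwork quintics with
$0 < |t| < 1$.

The construction rests on the observation that $F(x(z))$ is constant as soon as
\[
x_0(z) \cdots x_n(z) = -t \, \big( G(x(z)) - G(x(0)) \big).
\]
Given an approximate solution, we factor the right hand side along its Newton
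polygon and share the factors among $n+1$ new coordinates. We prove that this
process converges when the sharing follows a suitable rule.

\medskip

\noindent
{\bf Organization of the paper.}
Section~\ref{sec:data} is combinatorial. We describe there the Newton polygons
that the coordinates will have, and we choose them so as to exclude any algebraic
relation. Section~\ref{sec:stab} bounds the variation of a slope factor in terms
of the variation of the function being factored. In Section~\ref{sec:curves}, we
use this bound to prove the convergence of the iteration, deduce the main theorem
and discuss plane cubics.

\medskip

\noindent
{\bf Notations.}
We denote by $\OO$ the valuation ring of $K$, by $\kappa$ its residue field,
which is algebraically closed, and by $p \geq 0$ the characteristic of $\kappa$.
A bar indicates reduction to $\kappa$. We set $N = n+1$ and write
$e_0, \ldots, e_n$ for the standard basis vectors. For an integer $k$, we let
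$[k] \in \{0,1,2\}$ be its residue modulo $3$. The index $j$ runs over
$\{0, \ldots, n\}$ and the index $l$ over $\{3, \ldots, n\}$, which is empty when
$n = 2$.

An \emph{entire function} is a series $f = \sum c_i z^i \in K[[z]]$ with infinite
radius of convergence. For $r > 0$, the Gauss norm $|f|_r = \max_i |c_i| r^i$ is
multiplicative. An \emph{entire curve} in $\PP^n$ is given by $n+1$ entire
functions without common zero. We use the following classical facts \cite{Laz}. A
nonzero entire function is a convergent product $c z^d \prod_b (1 - z/b)$ over
its nonzero zeros, counted with multiplicity. The function
$\rho \mapsto \log |f|_{\exp \rho}$ is therefore convex and piecewise affine, and
its right slope at $\rho$ is the number of zeros in the disc
$|z| \leq \exp \rho$. Moreover, if $|f|_1 = 1$, the roots of $\bar f$ are the
reductions of the zeros of $f$ lying in $\OO$, with multiplicities.

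\section{Newton data} \label{sec:data}

We encode the Newton polygon of a coordinate $x_j$ by the function
$\varphi_j(\rho) = \log |x_j|_{\exp \rho}$. The coordinates $x_0, x_1, x_2$ will
take turns at being the largest one. The others will stay below them, at depths
which we can steer. In this section $\tau$ is a fixed positive real number.

\subsection{Patterns}

Consider positive integers $m_k$ and integers $w_{k,l}$, for $k \geq 1$. We
attach to them the numbers
\[
h_k = \frac{\tau}{m_k m_{k+1}}, \qquad
\rho_k = \sum_{i<k} h_i, \qquad
\nu_k = \sum_{i \leq k} m_i, \qquad
u_{k,l} = - \sum_{i<k} w_{i,l} \, h_i,
\]
so that $\rho_1 = u_{1,l} = 0$. For $k \geq 2$, we also set
\begin{equation} \label{eq:d}
d_{k,[k-1]} = d_{k,[k]} = 0, \quad
d_{k,[k+1]} = m_{k-1} + m_k + m_{k+1}, \quad
d_{k,l} = m_k + w_{k,l} - w_{k-1,l}.
\end{equation}

\begin{deftn} \label{def:pattern}
The family $(m_k, w_{k,l})$ is a \emph{pattern} if:
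\begin{itemize}
\item[(P1)] $m_1 = 1$, $w_{1,l} = -1$ for all $l$, and
$m_{k+1} = m_k - \sum_l w_{k,l}$ for all $k \geq 1$;
\item[(P2)] for $k \geq 2$ and all $l$, we have $d_{k,l} \geq 0$, and
$d_{k,l} = m_k$ whenever $p$ divides $m_k$;
\item[(P3)] $u_{k,l} > 0$ for $k \geq 2$ and all $l$, and $\rho_k \to +\infty$.
\end{itemize}
\end{deftn}

Given a pattern, the intervals $I_k = [\rho_k, \rho_{k+1}]$ cover $[0,+\infty)$.
Let $M$ be the continuous function which vanishes at $0$ and has slope $\nu_k$ on
$I_k$. For $\rho \in I_k$, we put
\begin{equation} \label{eq:phi}
\begin{aligned}
\varphi_{[k]}(\rho) &= M(\rho), &
\varphi_{[k-1]}(\rho) &= M(\rho) - m_k (\rho - \rho_k), \\
\varphi_{[k+1]}(\rho) &= M(\rho) - m_{k+1} (\rho_{k+1} - \rho), \quad &
\varphi_l(\rho) &= M(\rho) - u_{k,l} + w_{k,l} (\rho - \rho_k).
\end{aligned}
\end{equation}

\begin{lem} \label{lem:phi}
The formulas~\eqref{eq:phi} define continuous functions on $[0,+\infty)$ with the
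following properties.
\begin{itemize}
\item[a)] On $I_1$, we have $\varphi_1 = \rho$, $\varphi_2 = n\rho - \tau$ and
$\varphi_j = 0$ for $j \neq 1,2$.
\item[b)] For $k \geq 2$, the slope of $\varphi_j$ jumps by $d_{k,j}$ at
$\rho_k$, and $\sum_j d_{k,j} = N m_k$.
\item[c)] We have $\varphi_j \leq M$. In the interior of $I_k$, equality holds
only for $j = [k]$. At $\rho_k$ with $k \geq 2$, it holds exactly for $j = [k-1]$
and $j = [k]$.
\end{itemize}
\end{lem}

\begin{proof}
Let $k \geq 2$. At $\rho_k$, the formulas on $I_{k-1}$ and on $I_k$ both give
$\varphi_{[k-1]} = \varphi_{[k]} = M$ and $\varphi_l = M - u_{k,l}$. For the
index $[k-2] = [k+1]$, they both give $M - \tau/m_k$, because
$m_{k-1} h_{k-1} = \tau/m_k = m_{k+1} h_k$. This proves continuity, and c)
follows from (P3). Assertion a) holds because $m_2 = n-1$.

On both sides of $\rho_k$, the slope of $\varphi_{[k-1]}$ is $\nu_{k-1}$ and that
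of $\varphi_{[k]}$ is $\nu_k$. The slope of $\varphi_{[k+1]}$ goes from
$\nu_{k-1} - m_{k-1}$ to $\nu_k + m_{k+1}$, and that of $\varphi_l$ from
$\nu_{k-1} + w_{k-1,l}$ to $\nu_k + w_{k,l}$. The jumps are thus given
by~\eqref{eq:d}. By (P1), their sum is
\[
(m_{k-1} + m_k + m_{k+1}) + (N-3) m_k + (m_k - m_{k+1}) - (m_{k-1} - m_k)
= N m_k. \qedhere
\]
\end{proof}

\subsection{A nondegenerate pattern}

\begin{prop} \label{prop:pattern}
There exists a pattern with the following property. Any entire functions
$x_0, \ldots, x_n$ satisfying $\log |x_j|_{\exp \rho} = \varphi_j(\rho)$ for all
$j$ and all $\rho \geq 0$ are such that the $n$ functions $x_j$, $j \neq 2$, are
algebraically independent over $K$.
\end{prop}

\begin{proof}
If $n = 2$, we take $m_k = 1$ for all $k$. If $n \geq 3$, set $q = n-2$ and
choose an increasing sequence of integers $\mu_s \geq 2 n^2 s^n$ ($s \geq 1$),
congruent to $1$ modulo $q$ and not divisible by $p$. We list the vectors
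$w_k = \sum_l w_{k,l} \, e_l$, which determine the $m_k$ through (P1). The list
is divided into stages $s = 1, 2, \ldots$, each of which has four phases:
\begin{enumerate}
\item repeat the vector $-(e_3 + \cdots + e_n)$, which increases $m_k$ by $q$,
until $m_k$ reaches $\mu_s$;
\item for $l = 4, \ldots, n$, repeat $s^{l-3}$ times the vector $e_3 - e_l$;
\item repeat $\mu_s^2$ times the zero vector;
\item for $l = 4, \ldots, n$, repeat $s^{l-3}$ times the vector $e_l - e_3$.
\end{enumerate}
During the last three phases, $m_k = m_{k+1} = \mu_s$ and $h_k = \tau/\mu_s^2$.

Let us check that this is a pattern. Condition (P1) is clear. For $k \geq 2$, we
have $m_k \geq 2$, and all the $w_{i,l}$ lie in $\{-1,0,1\}$, so
$d_{k,l} \geq 0$. If $w_k \neq w_{k-1}$, then $m_k$ is one of the $\mu_s$, hence
is not divisible by $p$. This gives (P2). Each third phase has total length
$\tau$, so $\rho_k \to +\infty$. In a first phase, we have
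$h_k = \frac \tau q (\frac 1 {m_k} - \frac 1 {m_{k+1}})$, while the contributions
of phases 2 and 4 to $u_{k,l}$ cancel. Consequently, at the end of the first
phase of stage $s$, all the $u_{k,l}$ are equal to $\frac \tau q (1 - 1/\mu_s)$,
which is at least $\frac \tau {2q}$. In the rest of the stage, they differ from
this value by at most $\tau q s^n / \mu_s^2 < \frac \tau {2q}$. Since they
increase during first phases, (P3) holds.

During the third phase of stage $s$, the vector $\sum_l u_{k,l} \, e_l$ is
constant, equal to
\[
y_s = \frac \tau q \Big( 1 - \frac 1 {\mu_s} \Big) \sum_l e_l
+ \frac \tau {\mu_s^2} \sum_{l \geq 4} s^{l-3} (e_l - e_3).
\]
It converges to $y_\infty = \frac \tau q \sum_l e_l$. For a nonzero vector
$\lambda' = (\lambda_3, \ldots, \lambda_n)$, we have
\[
\frac{\mu_s^2}{\tau} \, \langle \lambda', y_s - y_\infty \rangle
= - \frac{\mu_s} q \sum_l \lambda_l
+ \sum_{l \geq 4} (\lambda_l - \lambda_3) \, s^{l-3}.
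\]
This is nonzero for large $s$. Indeed, if $\sum_l \lambda_l \neq 0$ the first
term dominates; otherwise the $\lambda_l$ are not all equal, and the second term
is a nonzero polynomial in $s$. Hence the convergent sequence
$\langle \lambda', y_s \rangle$ takes each value only finitely many times.

For each $s$, pick an index $k_s$ divisible by $3$ in the third phase of stage
$s$. When $n = 2$, take $k_s = 3s$ and ignore $\lambda'$ and $y_s$. Let
$\lambda = (\lambda_0, \lambda_1, \lambda') \in \Z^n$ be nonzero and let
$b \in \R$. We claim that the equality
$\sum_{j \neq 2} \lambda_j \varphi_j = b$ holds identically on $I_{k_s}$ for only
finitely many $s$. For $k = k_s$ and $\rho \in I_k$, its left hand side is
\[
\Big( \sum_{j \neq 2} \lambda_j \Big) M(\rho)
- \lambda_1 m_{k+1} (\rho_{k+1} - \rho) - \langle \lambda', y_s \rangle .
\]
Suppose that the claim fails. The last two terms are bounded independently of $s$
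whereas $M \to +\infty$, so $\sum_{j \neq 2} \lambda_j = 0$. Looking at the slope
in $\rho$, we get $\lambda_1 = 0$. The previous paragraph then gives
$\lambda' = 0$, and so $\lambda = 0$. This contradiction proves the claim.

Finally, suppose that there is a nontrivial polynomial relation
$\sum_\alpha c_\alpha x^\alpha = 0$ between the $x_j$, $j \neq 2$. At every
$\rho \geq 0$, two of its nonzero terms have the same norm. So every $\rho$
satisfies one of finitely many equalities
$\sum_{j \neq 2} \lambda_j \varphi_j(\rho) = b$ with $\lambda \neq 0$. As the
$\varphi_j$ are affine on $I_{k_s}$, one of these equalities holds identically on
$I_{k_s}$, for each $s$. This contradicts the claim.
\end{proof}

\section{Stability of slope factors} \label{sec:stab}

We need to know that extracting a factor from an entire function does not
increase relative errors. For slope factors of polynomials over discretely valued
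fields, Caruso, Roe and Vaccon \cite[Section~4.2]{CRV} derive estimates of this
kind from bounds on Euclidean remainders. We give a version for entire functions,
in which a slope factor may be split further along its reduction.

Let $\OO\langle z \rangle$ be the ring of power series over $\OO$ whose
coefficients tend to $0$. If $P \in \OO[z]$ has degree $d$ and its leading
coefficient is a unit, Weierstrass division \cite[Section~5.2.1]{BGR} says that
$\OO\langle z \rangle / (P)$ is a free $\OO$-module with basis
$1, z, \ldots, z^{d-1}$. In particular, taking the remainder modulo $P$ does not
increase $|\cdot|_1$.

\begin{prop} \label{prop:stab}
Let $H$ and $H^*$ be entire functions with $|H|_1 = |H^*|_1 = 1$. Assume that
$H = PQ$ and $H^* = P^* Q^*$, where $Q, Q^*$ are entire and $P, P^* \in \OO[z]$
have the same degree and unit leading coefficients. Then
\[
|P - P^*|_1 \leq |H - H^*|_1
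\]
in each of the two following cases:
\begin{itemize}
\item[(i)] $P(0) = P^*(0) = 1$ and $\bar P$ is coprime to $\bar Q^*$;
\item[(ii)] $Q(0) = Q^*(0) = 1$ and $\bar Q = \bar Q^* = 1$.
\end{itemize}
\end{prop}

\begin{proof}
Set $d = \deg P$. By multiplicativity of the norm, $Q$ and $Q^*$ lie in
$\OO\langle z \rangle$.

(i) We may assume $d > 0$. Write $P^* - P = zS$ with $\deg S < d$. In the ring
$\OO\langle z \rangle / (P)$, we have
\[
H^* - H = P^* Q^* = z Q^* \cdot S.
\]
The reduction of $zQ^*$ is coprime to $\bar P$. The determinant of the
multiplication by $zQ^*$ is thus a unit, and $zQ^*$ is invertible in this ring.
Hence $S$ is the remainder modulo $P$ of the product of $H^* - H$ by an element
of $\OO\langle z \rangle$, and the bound follows.

(ii) Here $Q^*$ is a unit of $\OO\langle z \rangle$, and $Q/Q^* = 1 + zV$ with
$V \in \OO\langle z \rangle$. Therefore
\[
(H^* - H)/Q^* = (P^* - P) - zP \cdot V.
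\]
Since $\deg(P^* - P) < \deg(zP)$, the polynomial $P^* - P$ is the remainder of
$(H^* - H)/Q^*$ modulo $zP$.
\end{proof}

\section{Entire curves} \label{sec:curves}

Let $F$ be as in~\eqref{eq:F}, with $G \in \OO[X_0, \ldots, X_n]$ homogeneous of
degree $N$. We work under the following hypothesis.

\begin{quote}
\textbf{(H)} We have $\bar G(e_j) \neq 0$ for all $j$. If $n \geq 3$, the
polynomials $\bar G(e_i + z e_j)$, $i \neq j$, have only simple roots.
\end{quote}

\noindent
The first condition implies that $\bar G(e_i + z e_j)$ has degree $N$ and nonzero
constant term. We set $\tau = -\log |t|$.

\subsection{A fixed point iteration}

\begin{theo} \label{theo:lift}
Assume \textbf{(H)}. Fix a pattern and a point
$\bar a = (\bar a_3, \ldots, \bar a_n) \in (\kappa^\times)^{n-2}$. To each lift
$a \in \OO^{n-2}$ of $\bar a$, one can attach entire functions
$x = (x_0, \ldots, x_n)$ in such a way that:
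\begin{itemize}
\item[(i)] $\log |x_j|_{\exp \rho} = \varphi_j(\rho)$ for all $j$ and all
$\rho \geq 0$;
\item[(ii)] $F(x(z)) = t \, G(x(0))$ for all $z$;
\item[(iii)] $x(0) = (1, 0, \xi(a), a_3, \ldots, a_n)$, where $|\xi(a)| \leq |t|$
and $|\xi(a) - \xi(a^*)| \leq |t| \cdot \max_l |a_l - a^*_l|$ for any two lifts
$a$ and $a^*$.
\end{itemize}
\end{theo}

We prove the theorem in three steps: we define a self-map $\Phi_a$ of a space of
factorizations, we estimate its effect on distances, and we show that its
iterates converge.

\medskip

\noindent
{\bf The iteration.}
Set $r_k = \exp \rho_k$. As $\rho_k$ is a rational multiple of $\tau$, we can fix
$\zeta_k \in K$ with $|\zeta_k| = r_k$. A \emph{frame} is a family
$P = (B, (P_{k,j})_{k \geq 2, \, 0 \leq j \leq n})$ of polynomials in $\OO[z]$
with unit leading coefficients such that
\[
\deg B = n, \qquad \deg P_{k,j} = d_{k,j}, \qquad P_{k,j}(0) = 1.
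\]
We say that $B$ has \emph{level} $1$ and that $P_{k,j}$ has level $k$. To a frame
$P$ and a lift $a$, we attach the functions
$\Pi_j = \prod_{k \geq 2} P_{k,j}(z/\zeta_k)$ and
\begin{equation} \label{eq:x}
x_0 = \Pi_0, \qquad x_1 = z \, \Pi_1, \qquad
x_2 = \frac{-t}{a_3 \cdots a_n} \, B \, \Pi_2, \qquad x_l = a_l \, \Pi_l,
\end{equation}
together with $H = G(x) - G(x(0))$. They are entire, since
$|P_{k,j}(z/\zeta_k) - 1|_r \leq r/r_k$ for $r \leq r_k$. For $\rho \geq 0$, we
have $\log |B|_{\exp \rho} = n \rho$ and
\[
\log |P_{k,j}(z/\zeta_k)|_{\exp \rho} = d_{k,j} \cdot \max(0, \rho - \rho_k).
\]
By Lemma~\ref{lem:phi}, assertion (i) of the theorem thus holds for every frame.

\begin{lem} \label{lem:H}
For every frame, the following statements hold.
\begin{itemize}
\item[a)] We have $|H|_1 = 1$ and $\bar H = z R_1$, where $R_1 \in \kappa[z]$ has
degree $n$ and depends only on $\bar a$.
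\item[b)] We have $\log |H|_{\exp \rho} = N M(\rho)$ for $\rho \geq 0$. Thus $H$
has $N$ zeros in $\OO$, $N m_k$ zeros of absolute value $r_k$ for each
$k \geq 2$, and no other zero.
\item[c)] For $k \geq 2$, a scalar multiple of $H(\zeta_k z)$ has norm $1$ and
reduction $z^{N \nu_{k-1}} R_k$, where
\[
R_k = \bar G \big( e_{[k-1]} + \gamma_k z^{m_k} e_{[k]} \big)
\big/ \bar G(e_{[k-1]})
\]
and $\gamma_k \in \kappa^\times$ depends only on $\bar a$ and on the reductions
of the polynomials of level less than $k$.
\end{itemize}
\end{lem}

\begin{proof}
a) The $\Pi_j$ reduce to $1$, so $x$ reduces to $(1, z, 0, \bar a)$. Hence
$\bar H = \bar G(1,z,0,\bar a) - \bar G(1,0,0,\bar a)$, which has degree $N$
because $\bar G(e_1) \neq 0$.

b) Let $\rho$ be in the interior of $I_k$. By Lemma~\ref{lem:phi}.c), the term
$G(e_{[k]}) \, x_{[k]}^N$ has larger norm than all the other terms of $G(x)$. Its
norm $\exp(N M(\rho))$ is also larger than $|G(x(0))|$, which is at most $1$.
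This gives the formula, which extends to all $\rho \geq 0$ by continuity.

c) Substitute $\zeta_k z$ for $z$ in~\eqref{eq:x}. Up to an error of strictly
smaller norm, each factor of level less than $k$ becomes its leading term and
each factor of level greater than $k$ becomes $1$. For $j = [k-1]$ and $j = [k]$,
the factor of level $k$ is $1$. We deduce that
\[
x_{[k-1]}(\zeta_k z) = \alpha \, (z^{\nu_{k-1}} + \varepsilon), \qquad
x_{[k]}(\zeta_k z) = \beta \, (z^{\nu_k} + \varepsilon')
\]
with $|\varepsilon|_1, |\varepsilon'|_1 < 1$ and
$|\alpha| = |\beta| = \exp M(\rho_k)$. The ratio $\beta/\alpha$ is the product of
a constant depending only on $t$ and the $\zeta_i$ by a fixed Laurent monomial in
the $a_l$ and the leading coefficients of level less than $k$. The latter are
units, so the reduction $\gamma_k$ of $\beta/\alpha$ depends only on their
reductions. The other coordinates have norm less than $|\alpha|$ by
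Lemma~\ref{lem:phi}.c), and $|G(x(0))| < |\alpha|^N$. Thus
$\alpha^{-N} H(\zeta_k z)$ reduces to
$\bar G(z^{\nu_{k-1}} e_{[k-1]} + \gamma_k z^{\nu_k} e_{[k]})$.
\end{proof}

Whatever the value of $\gamma_k$, there exists a factorization into pairwise
coprime polynomials
\begin{equation} \label{eq:R}
R_k = \prod_j R_{k,j}, \qquad \deg R_{k,j} = d_{k,j}, \qquad R_{k,j}(0) = 1.
\end{equation}
Indeed, recall that $\sum_j d_{k,j} = N m_k = \deg R_k$. If $n = 2$, only one
$d_{k,j}$ is nonzero and there is nothing to prove. If $n \geq 3$, hypothesis
\textbf{(H)} shows that $R_k$ is a product of $N$ pairwise coprime binomials of
the form $1 - b z^{m_k}$. When $p$ does not divide $m_k$, its roots are simple
and can be shared in any way. When $p$ divides $m_k$, condition (P2) gives
$d_{k,l} = m_k$, hence $d_{k,[k+1]} = 3 m_k$. We then give one binomial to each
index $l$ and three to the index $[k+1]$.

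We choose the factorizations~\eqref{eq:R} once and for all, by induction on $k$.
At step $k$, the element $\gamma_k$ is the one obtained when $\bar B = R_1$ and
$\bar P_{i,j} = R_{i,j}$ for $2 \leq i < k$. Let $\calF$ be the set of frames
with $\bar B = R_1$ and $\bar P_{k,j} = R_{k,j}$ for all $k$ and $j$. It is
nonempty and does not depend on the lift $a$.

Let $P \in \calF$. For $k \geq 2$, we set $P^+_{k,j} = \prod_b (1 - z/b)$, where
$b$ runs, with multiplicity, over the zeros of $H(\zeta_k z)$ such that $|b| = 1$
and $R_{k,j}(\bar b) = 0$. By Lemma~\ref{lem:H}.c) and coprimality, $P^+_{k,j}$
has degree $d_{k,j}$ and reduction $R_{k,j}$. By Lemma~\ref{lem:H}.b), these
polynomials account for all the zeros of $H$ outside $\OO$. As $H(0) = 0$, we get
\begin{equation} \label{eq:factor}
H = z \, B^+ \cdot \prod_{k \geq 2} \prod_j P^+_{k,j}(z/\zeta_k)
\end{equation}
for some polynomial $B^+$ of degree $n$. The infinite product reduces to $1$, so
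$B^+$ lies in $\OO[z]$ and reduces to $R_1$. We have defined a map
\[
\Phi_a : \calF \to \calF, \qquad P \mapsto \big( B^+, (P^+_{k,j}) \big).
\]

\medskip

\noindent
{\bf Propagation of errors.}
For $P, P^* \in \calF$, set $\delta_1(P,P^*) = |B - B^*|_1$ and
$\delta_k(P,P^*) = \max_j |P_{k,j} - P^*_{k,j}|_1$ for $k \geq 2$. All these
numbers are less than $1$.

\begin{lem} \label{lem:contract}
There are constants $\theta_k < 1$, depending only on the pattern, with the
following property. Let $P, P^* \in \calF$ and let $a, a^*$ be lifts of $\bar a$.
Put $\delta_i = \delta_i(P,P^*)$ for $i \geq 1$ and
$\delta_0 = \max_l |a_l - a^*_l|$, with $\delta_0 = 0$ if $n = 2$. Then, for all
$k \geq 1$:
\begin{equation} \label{eq:contract}
\delta_k \big( \Phi_a(P), \Phi_{a^*}(P^*) \big) \leq
\max \Big( \max_{0 \leq i < k} \delta_i, \;\; \theta_k \delta_k, \;\;
\max_{i > k} \frac{r_k}{r_i} \, \delta_i \Big).
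\end{equation}
\end{lem}

\begin{proof}
Let $\theta_k$ be the maximum of $\exp(\varphi_j(\rho_k) - M(\rho_k))$ over those
$j$ for which $x_j$ has a nonconstant factor of level $k$. We have
$\theta_1 = |t|$. For $k \geq 2$, the indices $[k-1]$ and $[k]$ are excluded, so
$\theta_k < 1$ by Lemma~\ref{lem:phi}.c). Denote by $\eta$ the right hand side
of~\eqref{eq:contract}, and by $x^*, H^*$ the functions attached to $P^*$ and
$a^*$.

Let $S$ and $S^*$ be corresponding polynomials of level $i$ in the two frames,
and put $r = r_k/r_i$. If $i \leq k$, then $r \geq 1$ and
$|S - S^*|_r \leq \delta_i r^{\deg S} = \delta_i |S|_r$. If $i > k$, then
$S - S^*$ has no constant term and $|S - S^*|_r \leq r \delta_i = r \delta_i |S|_r$.
The constant factors in~\eqref{eq:x} have relative error at most $\delta_0$. By
the ultrametric inequality, the relative error on a product is at most the
largest relative error on its factors. Since $|x_j|_{r_k} \leq \exp M(\rho_k)$,
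with an extra factor $\theta_k$ when $x_j$ has a nonconstant factor of level $k$,
we obtain
\[
|x_j - x^*_j|_{r_k} \leq \eta \cdot \exp M(\rho_k) \quad \text{for all } j.
\]
The form $G$ has integral coefficients, and removing a constant term does not
increase Gauss norms. Therefore
\[
|H - H^*|_{r_k} \leq |G(x) - G(x^*)|_{r_k}
\leq \eta \cdot \exp(N M(\rho_k)) = \eta \, |H|_{r_k}.
\]
For $k = 1$, we conclude by applying Proposition~\ref{prop:stab}.(ii) to the
factorizations of $H/z$ and $H^*/z$ given by~\eqref{eq:factor}. For $k \geq 2$,
we divide $H(\zeta_k z)$ and $H^*(\zeta_k z)$ by the same scalar, of absolute
value $|H|_{r_k}$, and apply Proposition~\ref{prop:stab}.(i) to their factors of
index $(k,j)$. This is allowed because the cofactors reduce to scalar multiples
of $z^{N \nu_{k-1}} R_k / R_{k,j}$, which is coprime to $R_{k,j}$.
\end{proof}

\medskip

\noindent
{\bf Convergence.}
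Lemma~\ref{lem:contract} does not make $\Phi_a$ a contraction. Errors pass from
lower to higher levels without damping, and $\theta_k$ and $r_k/r_{k+1}$ may tend
to $1$. The fact that $r_k \to +\infty$ is nevertheless enough.

\begin{lem} \label{lem:conv}
For each $k \geq 1$, the diameter of $\Phi_a^s(\calF)$ with respect to $\delta_k$
tends to $0$ when $s \to \infty$.
\end{lem}

\begin{proof}
The sets $\Phi_a^s(\calF)$ are nested, so this diameter decreases to a limit
$\Delta_k \in [0,1]$. We apply~\eqref{eq:contract} with $a^* = a$ and let $s$ go
to infinity. As the term of index $i > k$ is at most $r_k/r_i$, which tends to
$0$, we can pass to the limit and find
\begin{equation} \label{eq:limit}
\Delta_k \leq \max \Big( \max_{1 \leq i < k} \Delta_i, \;\; \theta_k \Delta_k,
\;\; \max_{i > k} \frac{r_k}{r_i} \, \Delta_i \Big).
\end{equation}
Set $E_k = \max_{i \leq k} \Delta_i$ and suppose that $E_k > 0$ for some $k$. Let
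$k_0 \leq k$ be the least index with $\Delta_{k_0} = E_k$. In~\eqref{eq:limit}
written for $k_0$, all the terms of index $i \leq k$ are strictly less than
$E_k$. For $i < k_0$ this is the minimality of $k_0$, for $i = k_0$ it is
$\theta_{k_0} < 1$, and for $k_0 < i \leq k$ it is $r_{k_0} < r_i$. So there
exists $k' > k$ with $E_k \leq (r_{k_0}/r_{k'}) \, \Delta_{k'}$, whence
\[
E_k / r_k \leq E_{k'} / r_{k'}.
\]
Repeating the argument, we get $E_k / r_k \leq 1/r_i$ for arbitrarily large $i$.
This contradicts $E_k > 0$.
\end{proof}

We can now finish the proof of Theorem~\ref{theo:lift}. Fix $P^0 \in \calF$. By
Lemma~\ref{lem:conv}, the sequence $\Phi_a^s(P^0)$ is Cauchy at each level. It
converges level by level to a frame $P^a \in \calF$. Using~\eqref{eq:contract}
and $r_i \to +\infty$ once more, we see that $\Phi_a(P^a) = P^a$. Let $x$ be
attached to $P^a$ and $a$. We already know (i). Comparing~\eqref{eq:x}
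with~\eqref{eq:factor} gives $x_0 \cdots x_n = -tH$, which is (ii).

Finally $x(0)$ has the shape announced in (iii), with
$\xi(a) = -t B(0) / (a_3 \cdots a_n)$. By induction on $s$,
Eq.~\eqref{eq:contract} shows that
$\delta_k(\Phi_a^s(P^0), \Phi_{a^*}^s(P^0)) \leq \max_l |a_l - a^*_l|$ for all
$k$. Taking $k = 1$ and passing to the limit yields (iii). \qed

\subsection{Zariski density}

\begin{theo} \label{theo:main}
Let $n \geq 2$, let $F$ be given by~\eqref{eq:F} and assume \textbf{(H)}. Let
$D \subset \PP^n$ be the hypersurface $F = 0$.
\begin{itemize}
\item[(i)] There exists an entire curve $\A^1 \to \PP^n \setminus D$ whose image
is Zariski dense in $\PP^n$.
\item[(ii)] If $n \geq 3$ and $D$ is irreducible, for instance smooth, there
exists an entire curve $\A^1 \to D$ whose image is Zariski dense in $D$.
\end{itemize}
\end{theo}

\begin{proof}
We apply Theorem~\ref{theo:lift} to the pattern of
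Proposition~\ref{prop:pattern}. For any choice of $a$, the Zariski closure of
$x(K)$ in $\A^{n+1}$ then has dimension at least $n$, and it is contained in the
hypersurface $F = t \, G(x(0))$. The functions $x_0$ and $x_1$ have no common
zero. Indeed $x_0$ has no zero in $\OO$, and for each $k \geq 2$ one of
$d_{k,0}$, $d_{k,1}$ vanishes. So $x$ defines an entire curve in $\PP^n$, and it
remains to choose $a$.

(i) Since $\bar G(e_0) \neq 0$ and $\kappa$ is infinite, there exists
$\bar a \in (\kappa^\times)^{n-2}$ with $\bar G(1,0,0,\bar a) \neq 0$. For any
lift $a$, the constant $c = t \, G(x(0))$ is nonzero. The curve thus omits $D$.
It is dense because the projection from $\{F = c\}$ to $\PP^n$ has finite fibres.

(ii) It suffices to find $a$ with $G(x(0)) = 0$, for then $x(K)$ is dense in the
affine cone over $D$. The polynomial
$\bar G(1,0,0,y,\bar a_4, \ldots, \bar a_n) \in \kappa[y]$ has degree $N$ and
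leading coefficient $\bar G(e_3)$. By \textbf{(H)}, its discriminant and its
constant term are nonzero when $\bar a_4 = \cdots = \bar a_n = 0$. They are
therefore nonzero for some $\bar a_4, \ldots, \bar a_n \in \kappa^\times$. Let
$\bar a_3$ be a root, necessarily simple and nonzero. Fix lifts
$a_4, \ldots, a_n$ and put $g(y) = G(1,0,0,y,a_4, \ldots, a_n)$. By Hensel's
lemma, $g$ has a root $b$ lifting $\bar a_3$, and $|g'(b)| = 1$.

Let $y$ vary in the disc $|y - b| \leq |t|$, and take $a = (y, a_4, \ldots, a_n)$.
We can write $G(x(0)) = g(y) + \varepsilon(y)$, where $\varepsilon(y)$ is the
product of $\xi(a)$ by a polynomial in $\xi(a)$ and $y$ with coefficients in
$\OO$. By Theorem~\ref{theo:lift}.(iii), the function $\varepsilon$ is bounded by
$|t|$ and is $|t|$-Lipschitz. The map
\[
y \mapsto y - \frac{g(y) + \varepsilon(y)}{g'(b)}
\]
is then a $|t|$-Lipschitz self-map of the disc. At its fixed point, we have
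$G(x(0)) = 0$.
\end{proof}

\begin{rem} \label{rem:dwork}
Hypothesis \textbf{(H)} depends only on $\bar G$ and holds on a dense Zariski
open set of reductions. As the lifts of a given $\bar G$ are Zariski dense in the
space of forms, the theorem applies to a nonempty open set of smooth
hypersurfaces, for every $K$ and every $n \geq 2$. If $p$ does not divide $N$, an
explicit example is the Dwork family $G = X_0^N + \cdots + X_n^N$. Here $D$ is
smooth for $0 < |t| < 1$, since a singular point would force $(-Nt)^N = 1$.
\end{rem}

\subsection{An example: plane cubics}

\begin{cor} \label{cor:cubic}
Let $E \subset \PP^2$ be a smooth cubic over $K$ whose $j$-invariant satisfies
$|j(E)| > 1$. Then some Zariski dense entire curve in $\PP^2$ omits $E$.
\end{cor}

\begin{proof}
In any characteristic, the Hesse cubic $X_0^3 + X_1^3 + X_2^3 + \mu X_0 X_1 X_2$
is smooth for $\mu^3 \neq -27$, and its $j$-invariant is
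$-\mu^3 (\mu^3 - 216)^3 / (\mu^3 + 27)^3$ (see \cite{AD}). The monic quartic
$S(S-216)^3 + j(E)(S+27)^3$ has the non-integral coefficient $j(E) - 648$. It
thus has a root $\mu^3$ with $|\mu| > 1$. Two smooth plane cubics over $K$ with
the same $j$-invariant are projectively equivalent. We may therefore assume that
$E$ is defined by~\eqref{eq:F} with $t = 1/\mu$ and $G = X_0^3 + X_1^3 + X_2^3$,
and Theorem~\ref{theo:main} applies.
\end{proof}

\begin{rem}
For $n = 2$, we can take $\zeta_k = t^{1-k}$, and the iteration only uses whole
slope factors. These are defined over any complete field containing the
coefficients of $H$ \cite{Laz}. If $t$ and $G$ are defined over a closed subfield
of $K$, we can start from a frame over that subfield, and the curve is defined
over it as well. For instance, for every prime $p$, the cubic
$X_0 X_1 X_2 + p \, (X_0^3 + X_1^3 + X_2^3) = 0$ is omitted by a dense entire
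curve with coefficients in $\Q_p$.
\end{rem}

The next proposition shows that the existence of a dense curve really depends on
the position of the cubic with respect to the absolute value.

\begin{prop} \label{prop:constant}
Let $K$ be the completion of the field of Puiseux series in $T$ over $\C$, and
let $E \subset \PP^2$ be a smooth cubic defined over $\C$. Then every entire
curve over $K$ omitting $E$ is algebraically degenerate.
\end{prop}

\begin{proof}
Let $F \in \C[X_0,X_1,X_2]$ be an equation of $E$ and let $x$ be a nonconstant
entire curve omitting $E$. The function $F(x)$ has no zero, so we may assume
$F(x) = 1$. We may also assume that no $x_j$ is identically zero and that
$y_1 = x_1/x_0$ is nonconstant. This meromorphic function omits at most one
value, so it takes two distinct values in $\C$. A path joining these values in
the Berkovich line goes through the Gauss point \cite{Ber}, which is thus the
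image of a point of type~2. After an affine change of the variable $z$, we may
therefore assume that $|y_1|_1 = 1$ and that $\bar y_1 \in \C(z)$ is nonconstant.
In particular $|y_1'|_1 = 1$.

Let $\partial = T \frac d {dT}$ act on coefficients, and set
$J = \det(x, \partial x, x')$. The gradient $\nabla F(x)$ is orthogonal to
$\partial x$ and $x'$, and its product with $x$ is $3$. By Cramer's rule,
\[
J \cdot \nabla F(x) = 3 \, \partial x \times x'.
\]
Write $|x|_r = \max_j |x_j|_r$. Since $E$ is smooth and defined over $\C$, the
Nullstellensatz gives $|\nabla F(x)|_r = |x|_r^2$. On the other hand,
$|\partial x|_r \leq |x|_r$ and $|x'|_r \leq |x|_r / r$. Hence $|J|_r \leq 1/r$
for all $r$, and $J = 0$.

Let $y_2$ be one of $x_2/x_0$ and $x_0/x_2$, chosen so that $|y_2|_1 \leq 1$. The
reductions $\bar y_1, \bar y_2 \in \C(z)$ satisfy a nonzero polynomial relation
$Q$ with complex coefficients. Set $v = Q(y_1,y_2)$, so that $|v|_1 < 1$. From
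$J = 0$, we get $y_1' \, \partial y_2 = y_2' \, \partial y_1$, and so
\[
y_1' \, \partial v = v' \, \partial y_1.
\]
Observe that $|\partial f|_1 < 1$ for every meromorphic $f$ with $|f|_1 \leq 1$.
If $v \neq 0$, write $v = T^b f$ with $b > 0$ and $|f|_1 = 1$. Then
$\partial v = T^b (bf + \partial f)$, so the left hand side has norm $|v|_1$,
while the right hand side has smaller norm. Thus $v = 0$, and the curve is
degenerate.
\end{proof}

We do not know whether a cubic over $\C_p$ with integral $j$-invariant can be
omitted by a dense entire curve.

\end{document}
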